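\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,mathtools,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Que}[Thm]{Question}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfm}{\mathfrak{m}}

\title{Delta invariants of polarized abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

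\begin{document}

\begin{abstract}
We find the optimal lower bound for the delta invariant of a polarized abelian variety, in every dimension and for every type of polarization.
For a principal polarization the bound is $2$, and it is attained exactly when an elliptic curve splits off.
The proof compares theta functions with Frobenius jets in positive characteristic.
\end{abstract}

\maketitle

\tableofcontents

Varieties are defined over $\mbC$, except for their reductions to positive characteristic, which are marked with a bar.

\section{Introduction}

\subsection{Delta invariants and singularities of theta divisors}

Let $L$ be an ample line bundle on a smooth projective variety $X$ of dimension $g$.
Two thresholds measure how singular the members of the linear systems $|mL|$ can be.
The \textit{alpha invariant} $\alpha(X,L)$ is governed by the most singular member.
The \textit{delta invariant} $\delta(X,L)$, introduced in \cite{FO18,BJ20}, is governed by averages over bases of $H^0(X,mL)$ (see Definition~\ref{def:delta}).
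It detects K-stability when $L=-K_X$, and for every $L$ it is the optimal exponent in the Moser--Trudinger inequality \cite{Zha24}.

For a principally polarized abelian variety the first threshold is classical.

\begin{Thm}[{\cite[Theorem 17.13]{Kol95}, \cite[Proposition 3.5]{EL97}}] \label{thm:KEL}
Let $(X,\Theta)$ be a principally polarized abelian variety.
Then $(X,\frac1m D)$ is log canonical for every $D\in|m\Theta|$.
Hence $\alpha(X,\Theta)=1$.
\end{Thm}

It is natural to look for the counterpart of this theorem for the second threshold.

\begin{Que} \label{que}
What is the least delta invariant of a principally polarized abelian variety of dimension $g$, and which varieties attain it?
\end{Que}

Theorem~\ref{thm:KEL} and the general comparison \cite[Theorem A]{BJ20} give $\delta(X,\Theta)\ge (g+1)/g$, which tends to $1$.
On surfaces, Abban and Zhuang \cite{AZ23} proved $\delta(X,L)\ge 3\varepsilon/(L^2)$, where $\varepsilon$ is the Seshadri constant.
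Together with the computation of Steffens \cite{Ste98}, this gives $\delta\ge2$ for Jacobians of curves of genus $2$.
We know of no earlier bound that holds for all $(X,\Theta)$ and stays away from $1$ as $g$ grows.

We answer Question~\ref{que} completely.
We say that $(X,\Theta)$ has an \textit{elliptic factor} if it is the product of a principally polarized elliptic curve and a principally polarized abelian variety, which may be a point.

\begin{Thm}[Main Theorem] \label{thm:main}
Let $(X,\Theta)$ be a principally polarized abelian variety of dimension $g\ge1$.
Then
\[
\delta(X,\Theta)\ge 2,
\]
and equality holds if and only if $(X,\Theta)$ has an elliptic factor.
\end{Thm}

Blowing up a point shows that $\delta(X,\Theta)<\mathrm{e}=2.718\ldots$ (Lemma~\ref{lem:upper}).
Thus the delta invariants of all principally polarized abelian varieties, of all dimensions, lie in $[2,\mathrm{e})$.

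By \cite[Theorem 2.2]{Zha24}, the Main Theorem has the following analytic form.
Here $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and $\mathcal{E}$ is the Monge--Amp\`ere energy, normalized by $\mathcal{E}(\varphi+c)=\mathcal{E}(\varphi)+c$.

\begin{Cor}
Let $\omega\in c_1(\Theta)$ be a K\"ahler form and let $0<\lambda<2$.
Then
\[
\sup\left\{\int_X \mathrm{e}^{-\lambda(\varphi-\mathcal{E}(\varphi))}\omega^g \;\middle|\; \varphi\in C^\infty(X,\mbR),\ \omega+dd^c\varphi>0\right\}<\infty .
\]
The same holds for some $\lambda>2$ if and only if $(X,\Theta)$ has no elliptic factor.
\end{Cor}

\subsection{Volumes, Frobenius jets, and centers of valuations}

The lower bound follows from an inequality for the whole volume function, which holds for every polarization.

\begin{Thm} \label{thm:volume}
Let $L$ be a polarization of type $(d_1,\dots,d_g)$ on an abelian variety $X$, where $d_1\mid\cdots\mid d_g$.
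Let $\mu\colon Y\to X$ be a birational morphism from a smooth projective variety, and let $E\subset Y$ be a prime divisor.
Then
\[
\vol(\mu^*L-sE)+\vol(\mu^*L-tE)\le (L^g)
\]
whenever $s,t\ge0$ and $s+t=d_g A_X(E)$.
In particular $\delta(X,L)\ge 2/d_g$.
This bound is attained for every type.
\end{Thm}

For $L=\Theta$ and $s=0$ we recover Theorem~\ref{thm:KEL}.

The proof of Theorem~\ref{thm:volume} takes place in characteristic $p$.
Let $q$ be a power of $p$.
The space of sections of $q\Theta$ and the space $\mcO_x/\mfm_x^{[q]}$ of Frobenius jets at a point $x$ both have dimension $q^g$.
We show that the restriction map between them is bijective for general $x$, and a translation moves such a point into the center of any given valuation.
The Frobenius jets carry a perfect pairing, under which two functions are orthogonal if their orders of vanishing add up to more than $q-1$ times the log discrepancy.
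Comparing dimensions gives the inequality.

The equality case is decided by the center $Z$ of a minimizing valuation.
If $Z$ is a point, the inequality is strict unless the Seshadri constant of $\Theta$ is $1$.
If $\dim Z>0$, it is strict unless $Z$ has the least possible degree.
In the first situation there is an elliptic factor, by a theorem of Nakamaye.
In the second the polarization splits, and we argue by induction.

Several ingredients come from earlier work.
Separation of Frobenius jets was studied by Musta\c{t}\u{a} and Schwede \cite{MS14}.
Hacon \cite{Hac15} used the Frobenius trace to prove a version of Theorem~\ref{thm:KEL} in characteristic $p$.
Pande \cite{Pan23} used the self-duality of the trace pairing to bound his Frobenius alpha invariant of Fano varieties by $1/2$.
Our treatment of theta functions relies on Mumford's descent theory for isogenies \cite{Mum70}.

Section~\ref{sec:prelim} collects the definitions and the results that we quote, and sets up the reduction to characteristic $p$.
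Section~\ref{sec:jets} proves Theorem~\ref{thm:volume}.
Section~\ref{sec:equality} treats the equality case and completes the proof of Theorem~\ref{thm:main}.
Section~\ref{sec:surfaces} computes the delta invariant of every principally polarized abelian surface.

\section{Preliminaries} \label{sec:prelim}

\subsection{Definition of delta invariants}

Let $X$ be a smooth projective variety of dimension $g$, and let $L$ be an ample line bundle on $X$.

A nontrivial valuation $v$ on $\mbC(X)$ is \textit{quasi-monomial} if it has the following description.
There are a smooth affine variety $U$, a birational morphism $\mu\colon U\to X$, and \'etale coordinates $y_1,\dots,y_g$ on $U$.
For some $j\ge1$, the locus $W=(y_1=\dots=y_j=0)$ is nonempty and irreducible, and
\[
K_{U/X}=\sum_{i=1}^j(A_i-1)\operatorname{div}(y_i)
\]
with integers $A_i\ge1$.
The valuation $v$ is monomial at the generic point of $W$, with weights $v(y_i)=\alpha_i>0$ for $i\le j$.
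Its \textit{log discrepancy} is $A_X(v)=\sum_{i\le j}\alpha_iA_i$, and its \textit{center} is the closure of $\mu(W)$.
The valuations $\ord_E$ of prime divisors $E$ over $X$ are the case $j=1$, $\alpha_1=1$.

For $\lambda\in\mbR$, let $\mcF^\lambda H^0(X,mL)$ be the space of sections $s$ with $v(s)\ge\lambda$.
Put
\[
f_v(t)\coloneqq\limsup_{m\to\infty}\frac{\dim\mcF^{mt}H^0(X,mL)}{h^0(X,mL)}.
\]
The function $f_v$ is nonincreasing, it equals $1$ for $t\le0$, and it vanishes for $t\gg0$.
The upper limit is a limit for all $t$, with at most one exception \cite[\S\S2--3]{BJ20}.
Therefore, if $f_v$ is continuous at $t$ and $\lambda_m/m\to t$, then
\begin{equation} \label{eq:limit}
\frac{\dim\mcF^{\lambda_m}H^0(X,mL)}{h^0(X,mL)}\longrightarrow f_v(t).
\end{equation}
For $v=\ord_E$ and $t\ge0$ we have $f_v(t)=\vol(\mu^*L-tE)/(L^g)$, which is continuous in $t$.

\begin{Def} \label{def:delta}
We set $S_L(v)\coloneqq\int_0^\infty f_v(t)\,dt$.
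The \textit{delta invariant} of $(X,L)$ is
\[
\delta(X,L)\coloneqq\inf_E\frac{A_X(E)}{S_L(\ord_E)},
\]
where $E$ runs over the prime divisors over $X$.
\end{Def}

The delta invariant depends only on the numerical class of $L$.
We use two general theorems about it.

\begin{Thm}[{\cite[Theorem E]{BJ20} and \cite[Theorem 1.1]{Xu20}; see also \cite{KL26}}] \label{thm:minimizer}
There is a quasi-monomial valuation $v$ such that $A_X(v)=\delta(X,L)\,S_L(v)$.
\end{Thm}

\begin{Thm}[{\cite[Theorem 1.2]{Zhu20}}] \label{thm:product}
For polarized smooth projective varieties $(X_1,L_1)$ and $(X_2,L_2)$ we have
\[
\delta(X_1\times X_2,L_1\boxtimes L_2)=\min\{\delta(X_1,L_1),\,\delta(X_2,L_2)\}.
\]
\end{Thm}

\subsection{Basics on polarized abelian varieties}

Let $X$ be an abelian variety of dimension $g$ over an algebraically closed field.
An ample line bundle $L$ on $X$ has no higher cohomology, and $h^0(X,L)=(L^g)/g!$ \cite[\S16]{Mum70}.
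In particular $h^0(X,m\Theta)=m^g$ for a principal polarization $\Theta$ and $m\ge1$.

The Seshadri constant $\varepsilon(X,\Theta)$ at a point $x$ does not depend on $x$.
If $0<c<\varepsilon(X,\Theta)$, then $H^0(X,m\Theta)$ surjects onto $\mcO_{X,x}/\mfm_x^{\lceil cm\rceil}$ for $m\gg0$ \cite[Theorem 5.1.17]{Laz04}.

\begin{Thm}[{\cite{Nak96}}] \label{thm:nakamaye}
If a complex principally polarized abelian variety $(X,\Theta)$ has no elliptic factor, then $\varepsilon(X,\Theta)>1$.
\end{Thm}

\begin{Lem} \label{lem:upper}
We have $\delta(X,\Theta)\le (g+1)/(g!)^{1/g}<\mathrm{e}$.
\end{Lem}

\begin{proof}
Let $v$ be the order of vanishing at a point, so that $A_X(v)=g$.
Counting conditions gives $f_v(t)\ge 1-t^g/g!$.
Hence $S_\Theta(v)\ge\frac{g}{g+1}(g!)^{1/g}$.
Finally, $(g+1)^g/g!=\prod_{i=1}^g(1+1/i)^i<\mathrm{e}^g$.
\end{proof}

\subsection{Reduction to positive characteristic} \label{sec:reduction}

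Fix a principally polarized abelian variety $(X,\Theta)$ and a quasi-monomial valuation $v$, given by $U$, $W$ and $y_1,\dots,y_g$ as above.
Let $Z$ be the center of $v$.
We write
\[
A\coloneqq A_X(v),\qquad f\coloneqq f_v,\qquad d\coloneqq\dim Z,\qquad c\coloneqq g-d\ge1 .
\]
Let $\mfa_\lambda$ be the sheaf of regular functions $h$ with $v(h)\ge\lambda$, and put
\[
\ell(\lambda)\coloneqq\length(\mcO_{X,Z}/\mfa_\lambda).
\]
Let $b_0>0$ be the least value of $v$ on the maximal ideal of $\mcO_{X,Z}$.
Fix an element $h_0$ of this ideal with $v(h_0)=b_0$.

Spread out all these data over a normal finitely generated subring of $\mbC$.
After inverting one element of this ring, we may assume the following.
\begin{itemize}
\item $X$ extends to an abelian scheme $\mathcal{X}$, and $\Theta$ extends to a relatively ample line bundle.
\item $U$ and $W$ extend to smooth schemes $\mathcal{U}$ and $\mathcal{W}$ with geometrically irreducible fibers, and $y_1,\dots,y_g$ are relative \'etale coordinates.
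\item On every fiber, $\mu$ is birational and the formula for $K_{U/X}$ holds.
\item $Z$ extends to a flat subscheme $\mathcal{Z}$ with geometrically integral fibers, and $\mathcal{W}\to\mathcal{Z}$ is dominant on every fiber.
\item On every fiber, $h_0$ is regular at the generic point of $\mathcal{Z}$ and has monomial order $b_0$ for the weights $\alpha_i$.
\end{itemize}
Now localize the base at a minimal prime over a large prime number $p$.
This gives a discrete valuation ring $R$, with uniformizer $\pi$.
Let $k$ be an algebraic closure of its residue field, and write $\bar X$, $\bar\Theta$, $\bar Z$, and so on, for the fibers over $k$.
The weights $\alpha_i$ define a monomial valuation $\bar v$ on $k(\bar X)$ with center $\bar Z$.
We define $\bar\mfa_\lambda$, $\bar\ell(\lambda)$ and $\mcF^\lambda H^0(\bar X,m\bar\Theta)$ by means of $\bar v$.

\begin{Lem} \label{lem:specialize}
For every $\lambda\in\mbR$ and $m\ge1$ we have
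\[
\dim\mcF^\lambda H^0(X,m\Theta)\le\dim\mcF^\lambda H^0(\bar X,m\bar\Theta)
\quad\text{and}\quad
\bar\ell(\lambda)\le\ell(\lambda).
\]
\end{Lem}

\begin{proof}
Let $\mfb_\lambda\subset\mcO_{\mathcal{U}}$ be the ideal generated by the monomials in $y_1,\dots,y_j$ of weight at least $\lambda$.
The quotient $\mcO_{\mathcal{U}}/\mfb_\lambda$ has a finite filtration whose graded pieces are copies of $\mcO_{\mathcal{W}}$.
So a local function $h$ with $v(h)\ge\lambda$ lies in $\mfb_\lambda$ wherever it is defined, and its reduction satisfies $\bar v(\bar h)\ge\lambda$.

The $R$-module $H^0(\mathcal{X},m\Theta)$ is free, and its formation commutes with base change.
The sections with $v\ge\lambda$ form a saturated submodule of rank $\dim\mcF^\lambda H^0(X,m\Theta)$.
Reducing this submodule proves the first inequality.

Let $O$ be the local ring of $\mathcal{X}$ at the generic point of the special fiber of $\mathcal{Z}$.
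Put $M=O/\{h\in O\mid v(h)\ge\lambda\}$.
This module has no $\pi$-torsion and is supported on $\mathcal{Z}$.
The local ring of $\mathcal{Z}$ at the same point is a discrete valuation ring with uniformizer $\pi$.
Hence $M/\pi M$ has length $\ell(\lambda)$.
Extension of scalars to $k$ preserves this length, because the special fiber of $\mathcal{Z}$ is geometrically integral.
The resulting module surjects onto $\mcO_{\bar X,\bar Z}/\bar\mfa_\lambda$.
\end{proof}

\section{Frobenius jets on abelian varieties} \label{sec:jets}

We keep the notation of Section~\ref{sec:reduction}.
From now on $q$ denotes a power of $p$.
For a closed point $z\in\bar X$, let $\mfm_z^{[q]}$ be the ideal generated by the $q$-th powers of the elements of $\mfm_z$, and put
\[
Q_z\coloneqq\mcO_{\bar X,z}/\mfm_z^{[q]}.
\]
This is a $k$-vector space of dimension $q^g$.

\subsection{Frobenius jets of theta functions}

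\begin{Prop} \label{prop:jets}
For every closed point $z\in\bar X$ there is a line bundle $M$, algebraically equivalent to $q\bar\Theta$, such that the restriction map
\[
H^0(\bar X,M)\longrightarrow M\otimes Q_z
\]
is bijective.
\end{Prop}

\begin{proof}
Let $F\colon\bar X\to\bar X^{(q)}$ be the relative Frobenius morphism.
It is an isogeny of degree $q^g$.
Let $G$ be its kernel.
The fiber of $F$ through a closed point $x$ is the $G$-orbit $\Spec Q_x$.

The line bundle $M_0=\bar\Theta^{\otimes q}$ is isomorphic to $F^*\bar\Theta^{(q)}$, so it is $G$-linearized.
Thus $H^0(\bar X,M_0)$ is a representation of $G$, of dimension $q^g$.
Let $\chi$ be a character of $G$.
Twisting the linearization by $\chi$ and descending \cite[\S12]{Mum70}, we identify the $\chi$-eigenspace with $H^0(\bar X^{(q)},N_\chi)$, where $N_\chi$ is a line bundle with $F^*N_\chi\cong M_0$.
This bundle is ample, and $(N_\chi^g)=(M_0^g)/\deg F=g!$.
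So every eigenspace has dimension one.
Since $G$ has finitely many characters, there is a closed point $x$ at which no nonzero eigenvector vanishes.

The kernel of $H^0(\bar X,M_0)\to M_0\otimes Q_x$ is a subrepresentation, because $\Spec Q_x$ is $G$-stable.
A representation of the finite commutative group scheme $G$ is a module over the finite-dimensional commutative $k$-algebra $\mcO(G)^\vee$.
Hence every nonzero finite-dimensional representation contains an eigenvector.
By the choice of $x$, the kernel is zero.
Both spaces have dimension $q^g$, so the map is bijective.

We take for $M$ the pullback of $M_0$ under translation by $x-z$.
\end{proof}

\subsection{The trace pairing}

For a closed point $z\in\bar Z$, let $\mcF^\lambda Q_z$ be the image of $\bar\mfa_\lambda$ in $Q_z$.

\begin{Lem} \label{lem:pairing}
There is a nondegenerate bilinear form on $Q_z$ for which $\mcF^\lambda Q_z$ and $\mcF^{\lambda'}Q_z$ are orthogonal whenever $\lambda+\lambda'>(q-1)A$.
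\end{Lem}

\begin{proof}
Choose local coordinates $x_1,\dots,x_g$ at $z$, so that
\[
Q_z=k[x_1,\dots,x_g]/(x_1^q,\dots,x_g^q).
\]
Let $\langle a,b\rangle$ be the coefficient of $(x_1\cdots x_g)^{q-1}$ in $ab$.
This form is nondegenerate.

Let $C$ be the $(\log_pq)$-th iterate of the Cartier operator on rational $g$-forms \cite[\S1.3]{BK05}.
It depends only on the function field and satisfies $C(h^q\eta)=hC(\eta)$.
For any \'etale coordinates $u_1,\dots,u_g$, any $\beta\in\mathbb{Z}^g$, and $\mathbf{1}=(1,\dots,1)$, we have
\begin{equation} \label{eq:cartier}
C(u^{\beta-\mathbf{1}}du)=
\begin{cases}
u^{\beta/q-\mathbf{1}}du, & \text{if } \beta\in q\mathbb{Z}^g,\\
0, & \text{otherwise}.
\end{cases}
\end{equation}
Put $\omega=dx_1\wedge\dots\wedge dx_g$, and define $\tau\colon\mcO_{\bar X,z}\to\mcO_{\bar X,z}$ by $C(h\omega)=\tau(h)\omega$.
By \eqref{eq:cartier}, $\langle a,b\rangle=\tau(ab)(z)^q$.

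We now work in the local ring $O$ of $\bar U$ at the generic point of $\bar W$.
Put
\[
\omega_{\log}=\frac{dy_1\wedge\dots\wedge dy_g}{y_1\cdots y_j}.
\]
Then $\omega=w\,\omega_{\log}$, where $w$ is a unit times $y_1^{A_1}\cdots y_j^{A_j}$.
In particular $\bar v(w)=A$.
The ring $O$ is generated over its subring $O^q$ of $q$-th powers by the monomials in $y_1,\dots,y_g$.
So the ideal $\mfb_\lambda O$ is generated over $O^q$ by the monomials of weight at least $\lambda$, where $y_{j+1},\dots,y_g$ have weight $0$.
It follows from \eqref{eq:cartier} that
\[
C(\mfb_\lambda O\cdot\omega_{\log})\subset\mfb_{\lambda/q}O\cdot\omega_{\log}.
\]
Applying this to $hw\,\omega_{\log}$, we obtain
\[
\bar v(\tau(h))+A\ge\frac{\bar v(h)+A}{q}.
\]
If $\bar v(h)>(q-1)A$, then $\bar v(\tau(h))>0$.
In that case $\tau(h)$ vanishes along $\bar Z$, and in particular at $z$.
Taking $h=ab$ proves the lemma.
\end{proof}

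\subsection{The volume inequality}

We call $t\in\mbR$ \textit{regular} if $f$ is continuous at both $t$ and $A-t$.
All but countably many real numbers are regular.

\begin{Prop} \label{prop:key}
Let $t$ be regular.
For each $q$, choose any closed point $z=z(q)\in\bar Z$.
Then
\[
f(A-t)\ \le\ \liminf_{q\to\infty}\frac{\dim Q_z/\mcF^{tq}Q_z}{q^g}\ \le\ 1-f(t).
\]
\end{Prop}

\begin{proof}
Let $M$ be as in Proposition~\ref{prop:jets}.
The line bundle $M\otimes\bar\Theta^{\otimes(1-q)}$ is algebraically equivalent to $\bar\Theta$, so it has a nonzero section.
Multiplication by this section embeds $H^0(\bar X,(q-1)\bar\Theta)$ in $H^0(\bar X,M)$ and does not decrease $\bar v$.
After trivializing $M$ at $z$, Proposition~\ref{prop:jets} and Lemma~\ref{lem:specialize} give
\begin{equation} \label{eq:compare}
\dim\mcF^\lambda H^0(X,(q-1)\Theta)\le\dim\mcF^\lambda Q_z
\quad\text{for all }\lambda .
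\end{equation}
Take $\lambda=tq$, divide by $q^g$, and use \eqref{eq:limit}.
This gives the second inequality.

By Lemma~\ref{lem:pairing} we have $\dim\mcF^{(A-t)q}Q_z\le\dim Q_z/\mcF^{tq}Q_z$.
So \eqref{eq:compare} with $\lambda=(A-t)q$ gives the first inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Suppose first that $L$ is principal.
Proposition~\ref{prop:key}, applied to $v=\ord_E$, gives $f(t)+f(A-t)\le1$ for all regular $t$.
By continuity of the volume, this holds for all $t\in[0,A]$.

In general, write $X=\mbC^g/\Lambda$.
Choose a basis $e_1,\dots,e_g,e'_1,\dots,e'_g$ of $\Lambda$ that is symplectic for $L$, with $\langle e_i,e'_i\rangle=d_i$.
The sublattice generated by the $e_i$ and the $(d_g/d_i)e'_i$ defines an isogeny $\rho\colon X'\to X$ with $\rho^*L\equiv d_g\Theta'$, where $\Theta'$ is principal.

Let $\rho'\colon Y'\to Y$ and $\mu'\colon Y'\to X'$ be the projections of $Y'=Y\times_XX'$.
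Let $E'$ be a component of $\rho'^*E$.
Since $\rho$ is \'etale, $A_{X'}(E')=A_X(E)$.
For $t\ge0$ we have
\[
\begin{split}
\frac{\vol(\mu^*L-tE)}{(L^g)}
&=\frac{\vol(d_g\mu'^*\Theta'-t\rho'^*E)}{d_g^{\,g}\,(\Theta'^g)}\\
&\le\frac{\vol(\mu'^*\Theta'-(t/d_g)E')}{(\Theta'^g)} .
\end{split}
\]
So the inequality for $L$ follows from the one for $\Theta'$.

The case $s=0$ shows that $\vol(\mu^*L-tE)=0$ for $t\ge d_gA_X(E)$.
Integrating the inequality over $0\le t\le d_gA_X(E)$ gives $2S_L(\ord_E)\le d_gA_X(E)$.
Hence $\delta(X,L)\ge2/d_g$.

Finally, let $(X,L)$ be a product of elliptic curves with polarizations of degrees $d_1,\dots,d_g$.
Let $E$ be a fiber of the projection to the last factor.
Then $A_X(E)=1$ and $f_{\ord_E}(t)=1-t/d_g$ on $[0,d_g]$, so $S_L(\ord_E)=d_g/2$.
\end{proof}

\section{Centers of minimizing valuations} \label{sec:equality}

In this section we prove the following.

\begin{Thm} \label{thm:centers}
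Let $(X,\Theta)$ be a principally polarized abelian variety.
Let $v$ be a quasi-monomial valuation with $A_X(v)=2S_\Theta(v)$, and let $Z$ be its center.
\begin{enumerate}
\item If $Z$ is a point, then $\varepsilon(X,\Theta)\le1$.
\item If $\dim Z>0$, then $Z$ is a translate of an abelian subvariety on which $\Theta$ induces a principal polarization.
\end{enumerate}
\end{Thm}

We keep the notation of Sections~\ref{sec:reduction} and~\ref{sec:jets}.
By Proposition~\ref{prop:key} we have $f(t)+f(A-t)\le1$ for every regular $t$.
For $t>A$ the second term equals $1$, so $f(t)=0$.
Since $\int_0^Af(t)\,dt=A/2$, we conclude that
\begin{equation} \label{eq:symmetric}
f(t)+f(A-t)=1\quad\text{for almost all }t>0 .
\end{equation}
In each case we show that \eqref{eq:symmetric} fails on an interval unless the stated conclusion holds.

\subsection{Some estimates on lengths and degrees}

\begin{Lem} \label{lem:length}
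\leavevmode
\begin{enumerate}
\item For given $q$ and $\lambda$, a general closed point $z\in\bar Z$ satisfies
\[
\dim Q_z/\mcF^\lambda Q_z\le q^d\,\bar\ell(\lambda).
\]
\item For $\lambda\ge A$ we have $\bar\ell(\lambda)\ge(\lambda/pA)^c$.
\end{enumerate}
\end{Lem}

\begin{proof}
Near a general point $z$ of $\bar Z$, the variety $\bar Z$ is smooth, and $\mcO_{\bar X}/\bar\mfa_\lambda$ has a filtration with $\bar\ell(\lambda)$ graded pieces, each isomorphic to $\mcO_{\bar Z}$.
The space $\mcO_{\bar Z,z}\otimes Q_z$ has dimension $q^d$.
So (1) follows from the right exactness of the tensor product.

By Lemma~\ref{lem:pairing}, $\mcF^{qA}Q_z$ is orthogonal to $\mcF^0Q_z=Q_z$, so it is zero.
Then (1) gives $\bar\ell(qA)\ge q^c$.
For (2), choose $q$ with $qA\le\lambda<pqA$.
\end{proof}

The next lemma is a special case of the Clifford--Severi inequality of Barja \cite{Bar15} and of its equality case \cite{BPS20}.
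Proposition~\ref{prop:jets} gives a short proof.

\begin{Lem} \label{lem:degree}
Suppose that $d\ge1$ and $(\Theta^d\cdot Z)\le d!$.
Then $Z$ is a translate of an abelian subvariety, and $(\Theta^d\cdot Z)=d!$.
\end{Lem}

\begin{proof}
Let $z$ be a smooth point of $\bar Z$, and let $M$ be as in Proposition~\ref{prop:jets}.
The sections of $M$ surject onto $M\otimes\mcO_{\bar Z,z}\otimes Q_z$, so $h^0(\bar Z,M|_{\bar Z})\ge q^d$.
Now $M$ differs from $q\bar\Theta$ by an algebraically trivial line bundle.
By Fujita's vanishing theorem \cite[Theorem 1.4.35 and Remark 1.4.36]{Laz04}, $M|_{\bar Z}$ has no higher cohomology for $q\gg0$.
By flatness,
\[
\chi(Z,\mcO_Z(q\Theta))\ge q^d\quad\text{for }q\gg0 .
\]

Let $Z'\to Z$ be the normalization.
The Hilbert polynomial of $\mcO_{Z'}/\mcO_Z$ is nonnegative for large arguments.
Hence, for $q\gg0$,
\[
\begin{split}
q^d&\le\chi(Z',\mcO_{Z'}(q\Theta))\\
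&=\frac{(\Theta^d\cdot Z)}{d!}\,q^d-\frac{(K_{Z'}\cdot\Theta^{d-1})}{2(d-1)!}\,q^{d-1}+O(q^{d-2}).
\end{split}
\]
It follows that $(\Theta^d\cdot Z)=d!$ and $(K_{Z'}\cdot\Theta^{d-1})\le0$.

The translation invariant $d$-forms on $X$ restrict to sections of $\mcO_{Z'}(K_{Z'})$, not all zero.
Since $\Theta$ is ample on $Z'$, a nonzero restriction has no divisorial zeros.
So any two nonzero restrictions are proportional.
This means that the Gauss map of $Z$ is constant.
Thus $Z$ lifts locally to an affine subspace of $\mbC^g$, and it is a translate of an abelian subvariety.
\end{proof}

\subsection{Case (1): the center is a point}

Let $Z=\{x\}$, and suppose that $\varepsilon\coloneqq\varepsilon(X,\Theta)>1$.
Take a regular $t$ with $b_0<t<\varepsilon b_0$.

The ideal $\mfa_{tq}$ contains $\mfm_x^{\lceil tq/b_0\rceil}$, and $t/b_0<\varepsilon$.
So $H^0(X,q\Theta)$ surjects onto $\mcO_{X,x}/\mfa_{tq}$ for $q\gg0$.
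Hence
\begin{equation} \label{eq:point1}
\lim_{q\to\infty}\frac{\ell(tq)}{q^g}=1-f(t).
\end{equation}

Let $z$ be the point $\bar Z$.
The function $\bar h_0$ lies in $\mfm_z$ and has $\bar v(\bar h_0)=b_0$.
Therefore $\bar h_0^{\,q}\in\mfm_z^{[q]}$ and $(\bar\mfa_{tq}:\bar h_0^{\,q})=\bar\mfa_{(t-b_0)q}$.
This gives
\[
\begin{split}
\dim Q_z/\mcF^{tq}Q_z&\le\length\ \mcO_{\bar X,z}/(\bar\mfa_{tq},\bar h_0^{\,q})\\
&=\bar\ell(tq)-\bar\ell((t-b_0)q).
\end{split}
\]
We bound the first term by Lemma~\ref{lem:specialize} and the second by Lemma~\ref{lem:length}(2).
Proposition~\ref{prop:key} and \eqref{eq:point1} then give
\[
f(A-t)\le 1-f(t)-\left(\frac{t-b_0}{pA}\right)^g<1-f(t).
\]
This holds for almost all $t\in(b_0,\varepsilon b_0)$, which contradicts \eqref{eq:symmetric}.
Assertion (1) of Theorem~\ref{thm:centers} is proved.

\subsection{Case (2): the center has positive dimension}

Let $d\ge1$ and put $D\coloneqq(\Theta^d\cdot Z)/d!$.
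By Lemma~\ref{lem:degree}, it is enough to show that $D\le1$.
Suppose that $D>1$.

For $t>0$ put
\[
u(t)\coloneqq\liminf_{q\to\infty}\frac{\bar\ell(tq)}{q^c}.
\]
Lemma~\ref{lem:length}(2) shows that $u(t)>0$.
Choosing $z(q)$ general in Proposition~\ref{prop:key} and using Lemma~\ref{lem:length}(1), we obtain
\begin{equation} \label{eq:positive1}
f(A-t)\le u(t)\quad\text{for regular }t>0 .
\end{equation}

Next we bound $1-f(t)$ from below.
Choose $b\ge1$ and sections $s_1,\dots,s_r\in H^0(X,b\Theta)$ that generate the ideal sheaf of $Z$.
Let $0<t<b_0/b$.
Filter $\mcO_{X,Z}/\mfa_{tq}$ by the powers of the maximal ideal.
The graded pieces are $\mbC(Z)$-vector spaces of total dimension $\ell(tq)$, and they vanish in degrees at least $tq/b_0$.
So there are $\ell(tq)$ monomials $s^\beta$, each with $|\beta|<tq/b_0$, that give bases of these pieces.

For each such $\beta$, choose a maximal set of sections of $(q-b|\beta|)\Theta$ whose restrictions to $Z$ are linearly independent.
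Since $q-b|\beta|\ge(1-bt/b_0)q$, this set has at least
\[
(D+o(1))\,(1-bt/b_0)^d\,q^d
\]
elements, uniformly in $\beta$ as $q\to\infty$.
Multiply these sections by $s^\beta$.
The products, for all $\beta$ together, are linearly independent modulo $\mcF^{tq}H^0(X,q\Theta)$.
Indeed, in a nontrivial relation, the terms with the least $|\beta|$ would give a nontrivial relation over $\mbC(Z)$ in one graded piece.

Since $\ell\ge\bar\ell$, it follows that
\begin{equation} \label{eq:positive2}
1-f(t)\ge D\,(1-bt/b_0)^d\,u(t)
\end{equation}
for regular $t\in(0,b_0/b)$.
In particular $u(t)$ is finite.
For small $t>0$ we have $D(1-bt/b_0)^d>1$.
Then \eqref{eq:positive1} and \eqref{eq:positive2} give $f(A-t)<1-f(t)$, which contradicts \eqref{eq:symmetric}.
This completes the proof of Theorem~\ref{thm:centers}.

\subsection{Proof of the Main Theorem}

The inequality $\delta(X,\Theta)\ge2$ is part of Theorem~\ref{thm:volume}.
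If $(X,\Theta)$ has an elliptic factor, then a fiber $E$ of the projection to that factor has $A_X(E)=1$ and $S_\Theta(\ord_E)=1/2$.
So $\delta(X,\Theta)=2$ in this case.

We prove the converse by induction on $g$, the case $g=1$ being trivial.
Suppose that $\delta(X,\Theta)=2$.
By Theorem~\ref{thm:minimizer} there is a quasi-monomial valuation $v$ with $A_X(v)=2S_\Theta(v)$.
If its center is a point, then $(X,\Theta)$ has an elliptic factor by Theorems~\ref{thm:centers}(1) and~\ref{thm:nakamaye}.

Otherwise, Theorem~\ref{thm:centers}(2) gives an abelian subvariety $B$ with $0<\dim B<g$ on which $\Theta$ is principal.
The lattice of $B$ is unimodular for the Riemann form, so it is an orthogonal direct summand of the lattice of $X$.
Hence
\[
(X,\Theta)\cong(B,\Theta_B)\times(B',\Theta_{B'})
\]
as polarized abelian varieties, with both factors principally polarized.
By Theorem~\ref{thm:product}, one of the two factors has delta invariant $2$.
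By induction that factor has an elliptic factor, and so does $(X,\Theta)$.
Theorem~\ref{thm:main} is proved.

\section{Principally polarized abelian surfaces} \label{sec:surfaces}

A principally polarized abelian surface is either a product of two elliptic curves or the Jacobian of a smooth curve of genus $2$.
The first case is covered by Theorem~\ref{thm:main}.
In the second case the Abban--Zhuang method gives the exact value.

\begin{table}[h]
\caption{Principally polarized abelian surfaces}
\centering
\begin{tabular}{llll}
\toprule
$(X,\Theta)$ & $\delta(X,\Theta)$ & Computed by & Ref. \\
\midrule
product of elliptic curves & $2$ & a fiber & Theorem~\ref{thm:main} \\
Jacobian & $36/17$ & blow-up of a point & Proposition~\ref{prop:genus2} \\
\bottomrule
\end{tabular}
\end{table}

\begin{Prop} \label{prop:genus2}
The Jacobian $(X,\Theta)$ of a smooth curve of genus $2$ has $\delta(X,\Theta)=36/17$.
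\end{Prop}

\begin{proof}
Embed the curve in $X$ using a Weierstrass point as base point.
Following \cite{Ste98}, let $\Gamma$ be its image under multiplication by $2$.
This map is birational onto $\Gamma$, and $\Gamma\equiv4\Theta$.
The six Weierstrass points give six smooth branches of $\Gamma$ at the origin.
Their tangent directions are the canonical images of these points, so they are distinct.

Let $\mu$ be the blow-up of the origin, with exceptional curve $E$, and let $\tilde\Gamma$ be the proper transform of $\Gamma$.
Then $(\tilde\Gamma^2)=-4$.
The Zariski decomposition $\mu^*\Theta-tE=P(t)+N(t)$ is given by
\[
N(t)=
\begin{dcases}
0, & 0\le t\le\tfrac43,\\
\frac{3t-4}{2}\,\tilde\Gamma, & \tfrac43\le t\le\tfrac32,
\end{dcases}
\]
and $P(3/2)\equiv0$.
Therefore
\[
S_\Theta(\ord_E)=\frac12\int_0^{4/3}(2-t^2)\,dt+\frac12\int_{4/3}^{3/2}2(3-2t)^2\,dt=\frac{17}{18}.
\]
Since $A_X(E)=2$, this gives $\delta(X,\Theta)\le36/17$.

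For $y\in E$ put
\[
S(y)\coloneqq\frac{2}{(\Theta^2)}\int_0^{3/2}(P(t)\cdot E)\left(\frac{(P(t)\cdot E)}{2}+\ord_y(N(t)|_E)\right)dt .
\]
By \cite{AZ22}, in the form of \cite[\S4]{Fuj23}, every prime divisor $E'$ over $X$ whose center contains the origin satisfies
\[
\frac{A_X(E')}{S_\Theta(\ord_{E'})}\ge\min\left\{\frac{36}{17},\ \inf_{y\in E}\frac1{S(y)}\right\}.
\]
We have $\ord_y(N(t)|_E)\le\frac16(N(t)\cdot E)$ and $(P(t)\cdot E)+(N(t)\cdot E)=t$.
Moreover $\frac{d}{dt}(P(t)^2)=-2(P(t)\cdot E)$.
Integration by parts gives
\[
S(y)\le\frac{1}{(\Theta^2)}\int_0^{3/2}t\,(P(t)\cdot E)\,dt=\frac12S_\Theta(\ord_E)=\frac{17}{36}.
\]
Translations preserve the numerical class of $\Theta$, so the same estimate holds at every point of $X$.
\end{proof}

\end{document}
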